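# Stable vacuum big bangs on closed manifolds of arbitrary topology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study which closed manifolds carry solutions of the Einstein vacuum equations with a stable, quiescent big bang. Fournodavlos, Rodnianski and Speck constructed open sets of such solutions on tori of dimension $n\ge10$. We prove that a closed $n$-manifold carries a subcritical quiescent big bang if and only if its tangent bundle admits a continuous field of subcritical Kasner endomorphisms. In that case the singularity occurs for a nonempty open set of initial data, and the asymptotic Kasner exponents can be prescribed up to an arbitrarily small uniform error. No global frame is needed, and the exponents may cross. We then decide this topological condition for all orientable manifolds. It never holds for $n\le9$. For $n=10$ it holds exactly when the tangent bundle has a subbundle of rank $3$ or $4$. It always holds for $n\ge11$, and orientability is used only for $n=11$. In particular, the sphere $S^n$ carries such a big bang if and only if $n\ge 11$.

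## 1. Introduction

### 1.1 Quiescent singularities of the vacuum equations

**Kasner exponents.** Vacuum initial data on an $n$-manifold $\Sigma$ consist of a Riemannian metric $g$ and a symmetric two-tensor $k$ satisfying
$$
R_g+(\operatorname{tr}k)^2-|k|^2=0,\qquad \operatorname{div}k-d\operatorname{tr}k=0. \tag{1.1}
$$
Such data have a maximal globally hyperbolic development [7]. The basic examples with a past singularity are the Kasner metrics
$$
\mathbf g_P=-dt^2+\sum_i t^{2p_i}(dx^i)^2,\qquad \sum_i p_i=\sum_i p_i^2=1, \tag{1.2}
$$
where $P=\operatorname{diag}(p_1,\dots,p_n)$ and $p_1\le\dots\le p_n$. Belinskii, Khalatnikov and Lifshitz [4] predicted that generic singularities in $3+1$ dimensions oscillate between Kasner states. Demaret, Henneaux and Spindel [14] observed that the oscillations should stop under the *subcriticality condition*
$$
p_n+p_{n-1}-p_1<1, \tag{1.3}
$$
and that this condition is compatible with (1.2) exactly when $n\ge10$.

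**Earlier results.** Analytic solutions with prescribed subcritical asymptotics were constructed in [1, 13]. Stable big bang formation was first proved by Rodnianski and Speck, with a scalar field [27] and in vacuum for $n\geq38$ [28]. Fournodavlos, Rodnianski and Speck [16] then treated every subcritical Kasner solution on the torus.

Oude Groeniger, Petersen and Ringström [24] removed the need for a background solution, and the resulting asymptotics are described in [18]. Their criterion is formulated with a global frame. Their main theorem assumes everywhere distinct exponents, which forces a finite cover of $\Sigma$ to be parallelizable.

With a scalar field, one also has results on $S^3$ and on hyperbolic manifolds [15, 29], and spatially localized theorems [5, 6, 31]. The localized theorem of Franco-Grisales [17] concerns $3+1$ dimensions. To our knowledge, open sets of quiescent vacuum big bangs were so far known only on manifolds finitely covered by parallelizable ones.

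**The problem.** We ask which closed manifolds carry a stable subcritical big bang in vacuum. A scalar field allows the normalized Weingarten map to be close to a multiple of the identity, which makes sense on any manifold. In vacuum, this map must be strongly anisotropic at every point. One must therefore find out whether the topology permits such an endomorphism field, and then reconcile it with (1.1).

### 1.2 Selected results

Let $\mathcal K_n$ be the set of symmetric $n\times n$ matrices whose eigenvalues satisfy (1.2) and (1.3). A *subcritical Kasner field* on $\Sigma$ is a continuous field of self-adjoint endomorphisms of $T\Sigma$, for some metric, with values in $\mathcal K_n$. The notion of subcritical big bang is made precise in Definition 2.1.

**Main Theorem 1** (Reduction to topology). *For a closed connected manifold $\Sigma$, the following are equivalent.*

1. *Some vacuum spacetime with Cauchy hypersurface $\Sigma$ has a subcritical big bang.*
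2. *There is a nonempty open set of vacuum initial data on $\Sigma$ all of whose maximal developments have a subcritical big bang.*
3. *$\Sigma$ admits a subcritical Kasner field.*

**Main Theorem 2** (Classification). *Let $n=\dim\Sigma$. The conditions above*

- *never hold if $n\le9$;*
- *hold for $n=10$ if and only if $T\Sigma$ has a subbundle of rank $3$ or $4$;*
- *hold for $n=11$ if $\Sigma$ is orientable, or more generally if $T\Sigma$ has a subbundle of rank $2$;*
- *always hold if $n\ge12$.*

The only manifolds left undecided are non-orientable $11$-manifolds without a field of two-planes. For them, Main Theorem 1 still gives the exact criterion.

### 1.3 The method

**From a Kasner field to exact data.** We first show that the momentum constraint puts no restriction on the shape of $k$, up to a small uniform error. The defect of an arbitrary tensor is cancelled by the averaged momentum of short waves, and a right inverse of the divergence removes what remains. The use of oscillations goes back to Nash [23], and waves are used to adjust conserved charges in [12, 21]. The Hamiltonian constraint becomes algebraic at large spatial scale, as in [1, 13].

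**From exact data to the singularity.** On each large ball the resulting data are close to one Kasner solution, which depends on the ball. We transplant each ball into a torus by localized gluing in the sense of Corvino and Schoen [9, 10]. Following Chruściel and Delay [8], a parity symmetry removes the cokernel. The stability theorem of [16], which we use without reproving it, then describes the past of the ball. Ringström [25] used localization to tori for future stability. Finally, we show that the local foliations agree asymptotically and combine into a global one.

**Outline.** Section 2 contains the definitions and the precise existence theorem. Main Theorem 2 is reduced to algebra and topology in Section 3. The initial data are constructed in Section 4. Their development is analyzed locally in Section 5 and globally in Section 6. The gluing lemma is proved in Appendix A.

## 2. Subcritical big bangs: definition, existence, and examples

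### 2.1 Definitions

Throughout, $\Sigma$ is closed and connected, $n\ge3$, and initial data are smooth. We use the convention $k(X,Y)=\mathbf g(\nabla_X\nu,Y)$, with $\nu$ the future unit normal. We write $\theta=\operatorname{tr}k$ and call $\theta^{-1}g^{-1}k$ the *normalized Weingarten map*. The Kretschmann scalar is denoted by $\mathfrak K$.

Put $c_n=\sqrt{(n-1)/n}$, and let $S^\circ$ be the trace-free part of an endomorphism $S$. If $S$ is self-adjoint and not scalar, then
$$
K[S]=\tfrac1n I+c_n\,S^\circ/|S^\circ| \tag{2.1}
$$
satisfies $\operatorname{tr}K[S]=\operatorname{tr}K[S]^2=1$.

**Definition 2.1.** A globally hyperbolic vacuum spacetime has a *subcritical big bang* if the past of some Cauchy hypersurface has the form
$$
(0,T_0]\times\Sigma,\qquad \mathbf g=-N^2dT^2+g_T,
$$
where the slices are Cauchy hypersurfaces and the following hold uniformly on $\Sigma$ as $T\to0$.

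- $N\to1$ and $T\theta\to1$.
- The eigenvalues of the normalized Weingarten map converge to functions satisfying (1.2) and (1.3).
- $\liminf T^4\mathfrak K>0$.

In such a spacetime, every past-directed timelike curve has finite length. Moreover, $\mathfrak K$ blows up along every past-inextendible causal curve, so no such curve acquires an endpoint in a $C^2$ extension.

### 2.2 Existence with prescribed exponents

**Theorem 2.2.** *Let $K_0$ be a subcritical Kasner field on $\Sigma$ and let $\epsilon>0$. There exist an integer $m$, vacuum data $(g,k)$ on $\Sigma$ with $\theta=1$, and a $C^m$ neighborhood $\mathcal U$ of $(g,k)$ in the set of all vacuum data, with the following properties.*

- ***Stable singularity.** The maximal development of every element of $\mathcal U$ has a subcritical big bang.*
- ***Prescribed asymptotics.** Along any past-inextendible causal curve starting at $x\in\Sigma$, the eigenvalues of the normalized Weingarten map converge. Their limits are within $\epsilon$ of the eigenvalues of $K_0(x)$.*

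This is the implication (3) $\Rightarrow$ (2) of Main Theorem 1, and (2) $\Rightarrow$ (1) is trivial. For (1) $\Rightarrow$ (3), apply (2.1) to the normalized Weingarten map of a slice with $T$ small. Since (1.3) is an open condition, the result is a subcritical Kasner field.

**Examples in dimension ten.** Suppose that $\Sigma^{10}$ is simply connected, $\chi(\Sigma)\ne0$, and $H^4(\Sigma;\mathbb Q)=0$. A subbundle of rank $3$ or $4$ would be orientable with zero rational Euler class, which would force $\chi(\Sigma)=0$. Hence $S^{10}$ and $S^2\times S^8$ carry no subcritical big bang. By contrast, $S^3\times S^7$ and $S^4\times S^6$ carry stable ones.

## 3. Existence of subcritical Kasner fields (Main Theorem 2)

### 3.1 Two algebraic lemmas

**Lemma 3.1.** *If a matrix in $\mathcal K_n$ has $i$ negative and $j$ positive eigenvalues, then $1/i+4/j<1$.*

*Proof.* Put $a=-p_1$, $b=p_{n-1}$ and $b'=p_n$. If $a\le0$ or $b\le0$, then (1.2) forces the exponents to be $(0,\dots,0,1)$, contradicting (1.3). So $a,b>0$, and $u:=1-b'>a+b$.

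Let $-S$ be the sum of the negative eigenvalues. The positive ones sum to $1+S$, and therefore
$$
1=\sum_l p_l^2\le b'^2+b(1+S-b')+aS .
$$
This gives $u(1+b')\le bu+(a+b)S<bu+uS$, that is, $S>1+b'-b\ge1$.

It follows that $ia\ge S>1$. Also $(j-1)b\ge1+S-b'>2-b$, so $jb>2$. Thus $1/i+4/j<a+2b\le a+b+b'<1$. $\square$

**Lemma 3.2.** *Let $i,j$ be positive integers with $i+j\le n$ and $1/i+4/j<1$. Suppose that $T\Sigma$ has a continuous field $B$ of self-adjoint endomorphisms whose eigenvalues $b_1\le\dots\le b_n$ satisfy $b_i<b_{n+1-j}$ everywhere. Then $\Sigma$ admits a subcritical Kasner field.*

*Proof.* Apply to $B$ the function $s\mapsto\min(\max(s,b_i),b_{n+1-j})$. The result is a continuous, nowhere scalar field $S$. Its lowest $i$ eigenvalues coincide, and so do its highest $j$. The eigenvalues of $K[S]$ therefore satisfy
$$
p_n+p_{n-1}-p_1=2p_n-p_1\le\Big(\frac4j+\frac1i\Big)^{1/2}\big(jp_n^2+ip_1^2\big)^{1/2}<1.\qquad\square
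$$

In particular, a subbundle of rank $i$ with $1/i+4/(n-i)<1$ suffices. One takes for $B$ the projection onto its orthogonal complement.

### 3.2 All dimensions other than twelve

**Dimensions $n\le10$.** By the Cauchy–Schwarz inequality and Lemma 3.1,
$$
9\le(i+j)(1/i+4/j)<i+j\le n .
$$
So $n\ge10$. If $n=10$, no eigenvalue vanishes and $(i,j)$ is $(3,7)$ or $(4,6)$. The negative eigenspaces of a subcritical Kasner field then form a subbundle of rank $3$ or $4$. The converse follows from Lemma 3.2.

**Dimension $n=11$.** A subbundle of rank $2$ suffices, since $1/2+4/9<1$. Every closed orientable manifold of dimension congruent to $3$ modulo $4$ has two pointwise independent vector fields [30, 2].

**Dimensions $n\ge13$.** Recall that the symmetric matrices having an eigenvalue of multiplicity at least $\mu$ form a finite union of $O(n)$-invariant submanifolds of codimension at least $\mu(\mu+1)/2-1$. Take $(i,j)=(3,7)$. The equality $b_3=b_{n-6}$ requires multiplicity at least $n-8$. The corresponding codimension is at least $(n-8)(n-7)/2-1$, which exceeds $n$ when $n\ge13$. By transversality, a generic field $B$ satisfies the hypothesis of Lemma 3.2.

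### 3.3 Dimension twelve

Take $(i,j)=(4,6)$ and let $Y$ be the $O(12)$-space of symmetric matrices with $b_4<b_7$. We need a section of the associated bundle $Y_\Sigma\to\Sigma$. The complement of $Y$ has codimension $9$, so $Y$ is $7$-connected.

**Step 1. For $d\le11$, the group $\widetilde H_d(Y;\mathbb Z)$ is a finite $2$-group.** Let
$$
Z=\{b_3<b_4=b_7<b_8\},\qquad V=Y\cup Z .
$$
The open set $V$ has a complement of codimension $14$, so it is $12$-connected. The set $Z$ is a closed submanifold of $V$ of codimension $9$. Taking spectral subspaces gives a homotopy equivalence from $Z$ to
$$
F=O(12)/\big(O(3)\times O(4)\times O(5)\big).
$$

The normal bundle of $Z$ consists of the trace-free symmetric endomorphisms of the four-dimensional eigenspace $E$. A reflection of $E$ reverses the orientation of this space, so the orientation character is $w=w_1(E)$. With $\Lambda=\mathbb Z[1/2]$, the Thom isomorphism gives, for $d\le11$,
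$$
\widetilde H_d(Y;\Lambda)\cong H_{d+1}(V,Y;\Lambda)\cong H_{d-8}(F;\Lambda^w).
$$

The homotopy fibre of $F\to BO(3)\times BO(4)$ is $O(12)/O(5)$, which is $4$-connected. The part of $H^*(BSO(4);\Lambda)$ that is odd under change of orientation begins with the Euler class, in degree $4$. Hence the group on the right vanishes for $d\le11$. The homology of the semialgebraic set $Y$ is finitely generated, and the claim follows.

**Step 2. The obstruction vanishes.** Let $SY_\Sigma$ be the fibrewise unreduced suspension. Let $\mathcal G$ be the group of fibrewise stable maps from $\Sigma\times S^0$ to $SY_\Sigma$. The inclusion of the two poles defines the stable cohomotopy Euler class $e\in\mathcal G$.

For a fibration with $r$-connected fibres over a complex of dimension at most $2r+1$, a section exists if and only if $e=0$ [19, Section 3]. This applies here with $r=7$.

The skeleta of $\Sigma$ filter $\mathcal G$, and the quotients are subquotients of $H^d(\Sigma;\pi^s_d(SY))$ with $d\le12$ and local coefficients. By Step 1 and Serre's mod-$\mathcal C$ Hurewicz theorem, these are finite $2$-groups.

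Let $q:G\to\Sigma$ be the bundle of four-planes in $T\Sigma$. Sending a plane to the projection onto its orthogonal complement defines a fibrewise map $G\to Y_\Sigma$. Therefore $e\circ q_+=0$. The Becker–Gottlieb transfer [3], followed by $q_+$, is a fibrewise stable self-map $u$ of $\Sigma\times S^0$ whose degree on each fibre is
$$
\chi\big(\mathrm{Gr}_4(\mathbb R^{12})\big)=\tbinom62=15 .
$$
We obtain $e\circ u=0$. Composition with $u$ acts as multiplication by $15$ on each quotient of the filtration, so it is injective. Thus $e=0$.

Given Main Theorem 1, this completes the proof of Main Theorem 2.

## 4. Vacuum data with a prescribed Weingarten map

### 4.1 The momentum constraint

**Proposition 4.1.** *Let $g_0$ be a continuous metric on $\Sigma$ and let $\sigma_0$ be a continuous, symmetric, $g_0$-trace-free two-tensor. Then $(g_0,\sigma_0)$ is a uniform limit of smooth pairs $(g,\sigma)$ with $\operatorname{tr}_g\sigma=0$ and $\operatorname{div}_g\sigma=0$.*

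*Proof.* Metrics of negative Ricci curvature are $C^0$-dense [20], and by Bochner's formula they have no conformal Killing fields. We may thus assume that $g_0$ and $\sigma_0$ are smooth and that $g_0$ has no conformal Killing field. Operators without a subscript refer to $g_0$.

**Step 1. Oscillating pairs.** Using a partition of unity, write
$$
\operatorname{div}\sigma_0=\sum_a c_a\,d\varphi_a .
$$
The sum is finite, $\varphi_a$ is a coordinate function on a small ball, and $c_a$ is compactly supported in that ball. Since $n\ge3$, there are smooth symmetric trace-free tensors $S_a$, compactly supported in these balls, with
$$
S_a(\nabla\varphi_a,\cdot)=0,\qquad |S_a|=1\ \text{ on }\operatorname{supp}c_a .
$$
After multiplying the $\varphi_a$ by constants and dividing the $c_a$ by them, we may assume that $d\varphi_a\pm d\varphi_b\ne0$ on $\operatorname{supp}S_a\cap\operatorname{supp}S_b$ whenever $a\ne b$.

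Fix a small $\eta>0$. For large $\lambda$, set
$$
s_\lambda=\sigma_0+\eta\sum_aS_a\cos\lambda\varphi_a,\qquad
g_\lambda=g_0+\frac4{\eta\lambda}\sum_ac_aS_a\sin\lambda\varphi_a .
$$
Then $g_\lambda-g_0=O(\lambda^{-1})$, while $\nabla g_\lambda$ is bounded and tends weak-$*$ to zero.

For a $g_0$-trace-free tensor $s$, let $D_\lambda s$ be the $g_\lambda$-divergence of its $g_\lambda$-trace-free part. With $\mu=dV_{g_\lambda}/dV_{g_0}$, we have
$$
(D_\lambda s)_i=\mu^{-1}\nabla_j\big(\mu\,g_\lambda^{jl}s_{li}\big)-\tfrac12\,g_\lambda^{jp}g_\lambda^{lq}s_{pq}\nabla_i(g_\lambda)_{jl}-\tfrac1n\nabla_i\operatorname{tr}_{g_\lambda}s. \tag{4.1}
$$

Take $s=s_\lambda$. The terms of order $\lambda$ cancel because $S_a$ is trace-free and annihilates $\nabla\varphi_a$. So each of the three terms in (4.1) is bounded. The first tends weak-$*$ to $\operatorname{div}\sigma_0$, and the third tends weak-$*$ to zero. In the second, every product oscillates except for the mean of $\cos^2\lambda\varphi_a$. Its limit is therefore
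$$
-\tfrac12\sum_a\eta\cdot\tfrac4\eta\,c_a|S_a|^2\cdot\tfrac12\,d\varphi_a=-\operatorname{div}\sigma_0 .
$$
Hence $D_\lambda s_\lambda$ is bounded and tends weak-$*$ to zero.

**Step 2. Exact correction.** By (4.1),
$$
D_\lambda s=\operatorname{div}s+A_\lambda\nabla s+B_\lambda s,
$$
where $A_\lambda=O(\lambda^{-1})$, and $B_\lambda$ is bounded and tends weak-$*$ to zero.

Let $\mathcal L$ be the conformal Killing operator and fix $p>n$. The operator $\operatorname{div}\mathcal L:W^{2,p}\to L^p$ is invertible. Thus $\mathcal S=\mathcal L(\operatorname{div}\mathcal L)^{-1}$ is bounded from $L^p$ to $W^{1,p}$ and compact from $L^p$ to $C^0$.

Put $E_\lambda=B_\lambda\mathcal S$. If $f_\lambda$ is bounded in $L^p$, then $\mathcal Sf_\lambda$ is precompact in $C^0$. It follows that
$$
E_\lambda f_\lambda\rightharpoonup0,\qquad \mathcal SE_\lambda f_\lambda\to0\ \text{ uniformly}. \tag{4.2}
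$$
Consequently $\|E_\lambda^2\|_{L^p\to L^p}\to0$. For large $\lambda$, the operator $I+E_\lambda$ therefore has a uniformly bounded inverse, and so does
$$
D_\lambda\mathcal S=I+E_\lambda+A_\lambda\nabla\mathcal S .
$$

Solve $D_\lambda\mathcal Sf_\lambda=-D_\lambda s_\lambda$. Then $f_\lambda$ is bounded in $L^p$. By Step 1 and (4.2) it tends weakly to zero, so $\mathcal Sf_\lambda\to0$ uniformly. Moreover, $\mathcal Sf_\lambda$ is smooth, because $D_\lambda\mathcal L$ has smooth coefficients and is elliptic for large $\lambda$.

The $g_\lambda$-trace-free part of $s_\lambda+\mathcal Sf_\lambda$ is $g_\lambda$-divergence-free. Its distance to $\sigma_0$ is $O(\eta)+o(1)$. We conclude by choosing first $\eta$ and then $\lambda$. $\square$

### 4.2 The Hamiltonian constraint at large scale

We denote by $\delta$ the Euclidean metric.

**Proposition 4.2.** *Let $K_0$ be a subcritical Kasner field and let $\epsilon>0$. There are a smooth metric $g_1$ and a smooth $g_1$-self-adjoint subcritical Kasner field $K_1$ whose eigenvalues are within $\epsilon$ of those of $K_0$. For all large $L$, there are also vacuum data $(g_L,k_L)$ with $\theta=1$ such that, for every $\rho$ and $m$,*
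$$
\|(g_L,k_L)-(\delta,K_1(x))\|_{C^m(B_\rho)}\to0\quad\text{as }L\to\infty,
$$
*uniformly in $x\in\Sigma$. Here $B_\rho$ is the ball of radius $\rho$ in normal coordinates of $L^2g_1$ centered at $x$.*

*Proof.* Apply Proposition 4.1 to the tensor $\sigma_0$ corresponding to $K_0^\circ$. We obtain a pair $(g,\sigma)$ such that $\sigma$ vanishes nowhere and $K_1:=K[g^{-1}\sigma]$ is as close to $K_0$ as we wish.

The change $(g,\sigma)\mapsto(\phi^{4/(n-2)}g,\phi^{-2}\sigma)$ preserves the trace and divergence conditions. It multiplies $g^{-1}\sigma$ by $\phi^{-2n/(n-2)}$. So we can choose $\phi$ such that the new pair $(g_1,\sigma_1)$ satisfies $|\sigma_1|=c_n$. Then $K_1=\frac1nI+g_1^{-1}\sigma_1$.

The pair
$$
g_L=\psi^{4/(n-2)}L^2g_1,\qquad k_L=\psi^{-2}L^2\sigma_1+\tfrac1ng_L
$$
solves (1.1) provided that
$$
-\tfrac{4(n-1)}{n-2}\Delta\psi+R\psi=c_n^2\big(\psi^{-(3n-2)/(n-2)}-\psi^{(n+2)/(n-2)}\big),
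$$
where $\Delta$ and $R$ refer to $L^2g_1$.

We have $R=O(L^{-2})$. The right-hand side vanishes at $\psi=1$ and has negative derivative there. Hence the constants $1\pm CL^{-2}$ are barriers, for $C$ large and independent of $L$. This gives a smooth solution with $\psi=1+O(L^{-2})$. Interior elliptic estimates on unit balls of $L^2g_1$ give the convergence of all derivatives. $\square$

## 5. The past of a nearly Kasner ball

### 5.1 Stability on the torus

Let $\mathbb T^n=\mathbb R^n/2\pi\mathbb Z^n$. We use the following form of the theorem of Fournodavlos, Rodnianski and Speck [16, Theorem 6.1 and the asymptotics in Section 6].

**Theorem 5.1** ([16]). *Let $P\in\mathcal K_n$ be diagonal. There exist $\beta\in(0,1)$, $C_0>0$ and $m\in\mathbb N$ with the following property. Given $\epsilon\in(0,1/2)$, consider vacuum data on $\mathbb T^n$ with $\theta=1$ that are sufficiently close to $(\delta,P)$ in $C^m$. Then the past of the initial hypersurface is*
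$$
(0,1]\times\mathbb T^n,\qquad \mathbf g=-N^2dt^2+g_t,
$$
*and the slices have mean curvature $1/t$.*

*There are a $g_t$-orthonormal frame $e_I=e_I^i\partial_i$, with connection coefficients $\gamma_{IJB}$, and a field $\kappa(x)$ of symmetric matrices, such that $\operatorname{tr}\kappa=\operatorname{tr}\kappa^2=1$, $|\kappa-P|<\epsilon$, and*
$$
\begin{gathered}
\|e_I^i\|_{C^1}+\|\gamma_{IJB}\|_{C^1}\le C_0t^{\beta-1},\\
\|N-1\|_{C^2}+\|t\,k_{IJ}-\kappa_{IJ}\|_{C^1}\le\epsilon t^\beta,\qquad t^4\mathfrak K\ge C_0^{-1}.
\end{gathered}\tag{5.1}
$$
*The norms involve derivatives with respect to $x$ only.*

In the notation of [16], $\beta=\min(\sigma,1-q)$, and our $k$ has the opposite sign. That paper works in Sobolev spaces of finite order. For smooth data, the metric is smooth by propagation of regularity, and the foliation is smooth by elliptic regularity.

By (5.1), causal curves satisfy $|dx/dt|\le C_1t^{\beta-1}$, where $C_1$ depends only on $P$. Fix $t_0\in(0,1/2)$, depending only on $P$, such that
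$$
\int_0^{2t_0}C_1t^{\beta-1}\,dt<\tfrac1{20}. \tag{5.2}
$$
Let $(g_*,k_*)$ be the data induced by $\mathbf g_P$ on $\{t=t_0\}$. We call the coordinates on this hypersurface $y$.

**Lemma 5.2.** *There is an integer $m'$ such that, for any $\epsilon\in(0,1/2)$, the following holds for all vacuum data on $\mathbb T^n$ sufficiently close to $(g_*,k_*)$ in $C^{m'}$, whatever their mean curvature. The maximal development contains a spacetime as in Theorem 5.1. In it, the initial hypersurface is a graph $t=f(x)\le2t_0$, on which $|x-y|<1/20$.*

*Proof.* Let a sequence of data tend to $(g_*,k_*)$. By Cauchy stability [26], their developments eventually contain $[t_0/4,2]\times\mathbb T^n$. The metrics converge there to $\mathbf g_P$, with as many derivatives as we need if $m'$ is large.

On each Kasner slice, the linearized mean curvature operator is $\Delta-|k|^2$, which is invertible. The implicit function theorem gives graphs of mean curvature $1/s$, for $s\in[t_0/2,1]$, which converge to the Kasner slices. The data on the graph with $s=1$ converge to $(\delta,P)$, so Theorem 5.1 eventually applies to them.

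In vacuum, a compact Cauchy hypersurface of given nonzero constant mean curvature is unique [22]. Thus the graphs are the slices of Theorem 5.1. Their normals converge to those of the Kasner slices. Hence the coordinates $(t,x)$ converge uniformly to $(t_0,y)$ on the initial hypersurface. $\square$

### 5.2 Transplanting a ball

Let $B\subset B'$ be the open balls of radii $1$ and $2$ in $\mathbb T^n$ centered at $y_0=(\pi/2,\dots,\pi/2)$. The next lemma is proved in Appendix A.

**Lemma 5.3** (Extension to the torus). *Given $m'$ and $\eta'>0$, there exist $m''$ and $\eta''>0$ with the following property. Any vacuum data on $\overline{B'}$ that are $\eta''$-close to $(g_*,k_*)$ in $C^{m''}$ agree on $B$ with vacuum data on $\mathbb T^n$ that are $\eta'$-close to $(g_*,k_*)$ in $C^{m'}$.*

In the spacetime of Lemma 5.2, set
$$
Q(r)=\{(t,x):\ 0<t<f(x),\ |x-y_0|<r\},\qquad Q=Q(1/2).
$$

**Proposition 5.4.** *Let $P\in\mathcal K_n$ and $\epsilon\in(0,1/2)$. There exist $\rho,m,\eta$ and a neighborhood $O$ of the origin in $B_\rho\subset\mathbb R^n$ with the following property.*

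*Suppose that vacuum data on $\Sigma$ are $\eta$-close to $(\delta,P)$ in $C^m$ on a coordinate ball $B_\rho$, and let $M$ be their maximal development. Then $I^-(\Sigma)\subset M$ contains, up to a constant rescaling of the metric, a copy of a region $Q$ as above. Moreover:*

1. *A past-inextendible causal curve starting in $Q(r)$, with $r\le9/20$, stays in $Q(r+1/20)$, and $t\to0$ along it.*
2. *A past-inextendible causal curve starting in $O$ lies in $Q(1/5)$ after its initial point.*
3. *If $\chi(x)$ is smooth and supported in $\{|x-y_0|\le3/10\}$, its extension by zero from $Q$ is smooth on $I^-(\Sigma)$.*

*Proof.* Rotate the coordinates $z$ on $B_\rho$ so that $P$ is diagonal. Replace $(g,k)$ by $(t_0^2g,t_0k)$ and put $y^i=y_0^i+t_0^{1-p_i}z^i$. This transforms $(\delta,P)$ into $(g_*,k_*)$. Choose $\rho$ so that the chart contains $\overline{B'}$, and let $O=\{|y-y_0|<1/10\}$.

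For $m$ large and $\eta$ small, Lemmas 5.3 and 5.2 give a spacetime $M'$ as in Theorem 5.1 whose data agree with ours on $B$. By (5.2), the coordinate $x$ varies by less than $1/20$ along any causal curve below the initial hypersurface of $M'$. Together with $|x-y|<1/20$, this shows that $Q$ lies in the domain of dependence of $B$. It also proves (1) and (2) in $M'$.

The domain of dependence of $B$ embeds in $M$. This is the standard locality property of maximal developments: each compact causal cone over $B$ can be attached to a thin neighborhood of $\Sigma$, and the maximality of $M$ applies.

A past-directed causal curve in $M$ starting in $Q(r)$ or $O$ can leave $Q$ only by reaching $t=0$. There $\mathfrak K\to\infty$, so it cannot be continued. This proves (1) and (2) in $M$.

Finally, $\mathfrak K$ is bounded along any convergent sequence in $M$, so $t$ is bounded below along it. Hence $Q\cap\{|x-y_0|\le3/10\}$ is closed in $I^-(\Sigma)$, which gives (3). $\square$

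## 6. Global asymptotics (Theorem 2.2)

### 6.1 The open set of data

Take $K_1$ and $(g_L,k_L)$ from Proposition 4.2. Decrease $\epsilon$ so that the solutions of $\operatorname{tr}\kappa=\operatorname{tr}\kappa^2=1$ within $\epsilon$ of the values of $K_1$ lie in a compact subset of $\mathcal K_n$.

For each $z\in\Sigma$, apply Proposition 5.4 with $P=K_1(z)$. We may assume that the resulting $\eta$ is less than $\epsilon$. In a neighborhood of $z$, the field $K_1$ is $\eta/4$-close to $P$ in a local orthonormal frame. Finitely many of these neighborhoods cover $\Sigma$.

Consequently, for $L$ large, every point of $\Sigma$ is the center of a ball on which $(g_L,k_L)$ satisfies the hypothesis of Proposition 5.4, with $\eta/2$ in place of $\eta$. Fix such an $L$, and choose finitely many of these balls whose sets $O_a$ cover $\Sigma$. The hypotheses on these balls continue to hold throughout a $C^m$ neighborhood $\mathcal U$ of $(g_L,k_L)$.

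Consider any data in $\mathcal U$, with the corresponding regions $Q_a$ and coordinates $(t_a,x_a)$. We undo the constant rescalings, which changes only the constants in (5.1), and we use a common exponent $\beta$. By Proposition 5.4(2), the sets $Q_a(1/5)$ cover $I^-(\Sigma)$.

Choose $\chi_a=\chi(x_a)\ge0$ as in Proposition 5.4(3), with $\chi=1$ on $\{|x-y_0|\le1/5\}$. Define
$$
\tau_a=\int_0^{t_a}N_a\,dt,\qquad \widehat\chi_a=\frac{\chi_a}{\sum_b\chi_b},\qquad T=\sum_a\widehat\chi_a\tau_a ,
$$
where the integral is taken at fixed $x_a$. The function $T$ is smooth on $I^-(\Sigma)$. We show that its level sets give the foliation in Definition 2.1.

### 6.2 Comparison of the local foliations

**Step 1. Estimates in one region.** Let $e_0=N^{-1}\partial_t$, and measure tensors by their components in the frame $(e_0,e_I)$. We regard $\kappa$ as a spacetime tensor that vanishes on $e_0$. For a function $v$,
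$$
\begin{aligned}
\nabla^2v(e_0,e_0)&=e_0e_0v-N^{-1}(e_IN)\,e_Iv,\\
\nabla^2v(e_I,e_0)&=e_Ie_0v-k_{IJ}\,e_Jv,\\
\nabla^2v(e_I,e_J)&=e_Ie_Jv-\gamma_{IJB}\,e_Bv-k_{IJ}\,e_0v .
\end{aligned}
$$
We have $e_0\tau_a=1$ and $e_0\chi_a=0$. The first two $x$-derivatives of $\tau_a$ are $O(t^{1+\beta})$. Thus (5.1) gives
$$
\begin{gathered}
\tau_a=t\,(1+O(t^\beta)),\qquad \nabla\tau_a=-e_0+O(t^\beta),\qquad \nabla^2\tau_a=-t^{-1}\big(\kappa+O(t^\beta)\big),\\
\nabla\chi_a=O(t^{\beta-1}),\qquad \nabla^2\chi_a=O(t^{\beta-2}).
\end{gathered}\tag{6.1}
$$

The curvature of the slices is $O(t^{2\beta-2})$. The Gauss, Codazzi and vacuum equations then give $\mathrm{Riem}=O(t^{-2})$ and
$$
t^2\,\mathrm{Riem}_{IJKL}=\kappa_{IK}\kappa_{JL}-\kappa_{IL}\kappa_{JK}+O(t^\beta). \tag{6.2}
$$

**Step 2. The time functions agree.** Let $\tau(p)$ be the supremum of the lengths of past-directed causal curves from $p$. If $p\in Q_a(9/20)$, these curves stay in $Q_a$. Their length is then at most $\int_0^{t_a}\sup_xN_a\,dt$, while the normal line has length $\tau_a$. Hence
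$$
\tau=t_a\big(1+O(t_a^\beta)\big)\quad\text{on }Q_a(9/20). \tag{6.3}
$$
Since $1/2\le N_a\le 3/2$, the functions $\tau$, $\tau_a$ and $t_a$ are also uniformly comparable there. From now on, $o(1)$ denotes a quantity that tends to zero uniformly as $\tau\to0$.

**Claim 6.1.** *On $Q_a(2/5)\cap Q_b(2/5)$, one has $e_0^a-e_0^b=o(1)$ and $\kappa_a-\kappa_b=o(1)$.*

*Proof.* Follow the integral curve of $u=e_0^b$ to the past, with parameter $s=\tau_b$. It stays in $Q_a(9/20)$. Set
$$
\Gamma=-\mathbf g(e_0^a,u)=N_a\,\frac{dt_a}{ds}\ge1 .
$$
By (6.3), $t_a=s(1+O(s^\beta))$ along the curve. Therefore
$$
\int_{s/2}^s(\Gamma-1)\,ds'=O(s^{1+\beta}).
$$

In their respective frames, $\nabla e_0^a$ and $\nabla_uu$ are $O(s^{-1})$. The components of either normal in the frame of the other are bounded by $\Gamma$. Hence $|d\Gamma/ds|\le C\,\Gamma^2/s$.

The function $1-1/\Gamma$ thus lies between $0$ and $\Gamma-1$, and it is Lipschitz on $[s/2,s]$ with constant $O(s^{-1})$. Since its mean on that interval is $O(s^\beta)$, it is $O(s^{\beta/2})$ at $s$. This proves the first assertion. In particular, the two frames differ by a spatial rotation up to $o(1)$, so our estimates can be read in either frame.

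By (6.2) and (6.3), the endomorphisms induced by $\kappa_a$ and $\kappa_b$ on two-forms differ by $o(1)$. A symmetric matrix of rank at least $3$ is determined up to sign by its action on two-forms. This is the algebraic fact behind the Beez–Killing rigidity theorem. Our matrices have trace $1$, have rank at least $10$ by Lemma 3.1, and range in a compact set. The second assertion follows by compactness. $\square$

### 6.3 The global foliation

By Claim 6.1, (6.1) and (6.3), we have $\nabla\widehat\chi_a=O(\tau^{\beta-1})$ and $\nabla^2\widehat\chi_a=O(\tau^{\beta-2})$. Since $\sum_a\widehat\chi_a=1$, we obtain on $Q_b(2/5)$
$$
T=\tau\,(1+o(1)),\qquad \nabla T=-e_0^b+o(1),\qquad \nabla^2T=-T^{-1}\big(\kappa_b+o(1)\big). \tag{6.4}
$$

The function $T$ is comparable to $t_a$ on $\operatorname{supp}\chi_a$. So for $T_0$ small, the gradient $\nabla T$ is timelike on $\{T\le2T_0\}$, and the sets $\{T_1\le T\le2T_0\}$ with $T_1>0$ are compact.

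Every inextendible causal curve meets $\Sigma$, and $T$ is bounded below by a positive constant near $\Sigma$. Towards the past, $T\to0$ along the curve. After decreasing $T_0$, the curve therefore meets each level set $\{T=T_1\}$ with $T_1\le T_0$ exactly once. These level sets are Cauchy hypersurfaces, and their normal flow gives the product form in Definition 2.1.

The lapse of this foliation is $N=|\mathbf g(\nabla T,\nabla T)|^{-1/2}$. Its second fundamental form is the restriction of $-N\nabla^2T$. By (6.4), we have $N\to1$ and $T\theta\to1$, and the normalized Weingarten map equals $\kappa_b(x_b)+o(1)$. The lower bound on $T^4\mathfrak K$ follows from (5.1).

Along any past-inextendible causal curve in $Q_b$, the coordinate $x_b$ converges at the uniform rate $O(T^\beta)$. Since $\kappa_b$ is Lipschitz, the eigenvalues converge uniformly to eigenvalues of $\kappa_b$. These satisfy (1.2) and (1.3). The development thus has a subcritical big bang.

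Finally, a causal curve starting at $x\in O_b$ remains in $Q_b(1/5)$. By the choices in Section 6.1, its limiting exponents are within a fixed multiple of $\epsilon$ of the eigenvalues of $K_0(x)$. As $\epsilon$ was arbitrary, this proves Theorem 2.2, and with it Main Theorem 1. $\square$

## Appendix A. Technical arguments on the extension to the torus (Section 5)

We prove Lemma 5.3. Let $D=\mathbb T^n\setminus(\overline B\cup-\overline B)$. This is a smooth connected domain containing the coordinate circles through the origin. The balls $B'$ and $-B'$ are disjoint.

We call a tensor *even* if it is invariant under $y\mapsto-y$. The components of an even vector field are odd functions, so they have zero mean.

Let $\Phi(g,k)$ denote the left-hand sides of (1.1), with the index of the second one raised. We will correct only $k$. With $\pi=w-(\operatorname{tr}w)g_*$, the linearization in $k$ at $(g_*,k_*)$ is
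$$
\mathcal Aw=\big(-2(k_*)_{ij}\pi^{ij},\ \partial_i\pi^{ij}\big).
$$
We invert it with Bogovskiĭ operators, which are used for the constraints in [21].

**Step 1. The scalar divergence.** On a domain star-shaped with respect to a ball, the Bogovskiĭ operator is pseudodifferential of order $-1$ and preserves support in the closure of the domain [11]. It solves $\operatorname{div}v=f-\omega\int f$, where $\omega$ is a bump function of integral one.

Patch finitely many such operators on $D$ with a partition of unity. Since $D$ is connected, any two of the bump functions differ by the divergence of a field in $C_c^\infty(D)$. We can also prescribe the mean of $v$, by adding divergence-free fields supported in thin tubes around the coordinate circles.

We obtain a pseudodifferential operator $\mathcal B=(\mathcal B^i)$ of order $-1$ on $\mathbb T^n$. If $f$ is supported in $\overline D$ and $\int f=0$, then $\mathcal Bf$ is supported in $\overline D$ and
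$$
\partial_i\mathcal B^if=f,\qquad \int\mathcal B^if=0 .
$$

**Step 2. A right inverse of $\mathcal A$.** Let $(f,V)$ be even and supported in $\overline D$. Define
$$
u^{ij}=\mathcal B^iV^j,\qquad b^{lij}=\mathcal B^l(u^{ij}-u^{ji}),\qquad c^{lij}=-\tfrac12\big(b^{lij}-b^{ilj}-b^{jli}\big).
$$
Then $c^{lij}=-c^{ilj}$ and $c^{lij}-c^{lji}=-b^{lij}$. So $\pi_1^{ij}=u^{ij}+\partial_lc^{lij}$ is symmetric and $\partial_i\pi_1^{ij}=V^j$.

Since $p_1\ne0$, there is a smooth divergence-free tensor $\pi_*=\phi(y^2,\dots,y^n)\,\partial_1\otimes\partial_1$, supported in $D$, with $\int k_*\cdot\pi_*=1$. Put
$$
f'=-\tfrac12f-k_*\cdot\pi_1,\qquad f''=f'-\Big(\int f'\Big)k_*\cdot\pi_* .
$$
The function $f''$ has zero mean. The symmetric part $W^{ab}$ of $\mathcal B^a\mathcal B^bf''$ then satisfies $\partial_a\partial_bW^{ab}=f''$.

The contraction $U^{iajb}\mapsto(k_*)_{ij}U^{iajb}$ maps algebraic curvature tensors onto symmetric tensors. To see this, note that its transpose is the Kulkarni–Nomizu product with $k_*=\operatorname{diag}(k_1,\dots,k_n)$. An element $h$ of the kernel of the transpose satisfies, for distinct $i,j,l$,
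$$
h_{jl}k_i=0,\qquad h_{ii}k_j+h_{jj}k_i=0 .
$$
At least three of the $k_i$ are nonzero, so $h=0$.

Choose $U$, depending linearly on $W$, whose contraction is $W$. The tensor $\pi_2^{ij}=\partial_a\partial_bU^{iajb}$ is symmetric and divergence-free, and $k_*\cdot\pi_2=f''$. Thus
$$
\pi=\pi_1+\Big(\int f'\Big)\pi_*+\pi_2
$$
solves the linear system.

Averaging over the reflection gives a right inverse $\mathcal R$ of $\mathcal A$ on even pairs supported in $\overline D$. It preserves evenness and support in $\overline D$. It is pseudodifferential, of order $0$ in $f$ and order $-1$ in $V$. In particular it maps $X^r=H^r\times H^{r-1}$ to $H^r$ for every $r\geq 0$.

**Step 3. The nonlinear problem.** Cut off the difference between the given data and $(g_*,k_*)$ with a function supported in $B'$ and equal to $1$ near $\overline B$. Add the reflected copy on $-B'$. This gives an even pair $(g,\widehat k)$ on $\mathbb T^n$, with $\Phi(g,\widehat k)$ supported in $\overline D$.

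We solve
$$
w=\mathcal RF(w),\qquad F(w)=\mathcal Aw-\Phi(g,\widehat k+w),
$$
among even tensors supported in $\overline D$. A fixed point satisfies $\Phi(g,\widehat k+w)=0$. Schematically,
$$
F(w)=-\Phi(g,\widehat k)+\big(a_1w+a_2ww,\ a_3\partial w+a_4w\big).
$$
The coefficients are smooth, $a_2$ is bounded, and $a_1,a_3,a_4$ are small with $\eta''$.

Fix an integer $s>m'+n/2+1$ and let $m''=s+2$. For $\eta''$ small, $\mathcal RF$ is a contraction of a ball of radius $O(\eta'')$ in $H^s$. Its fixed point gives vacuum data that agree with the given ones on $B$ and are $\eta'$-close to $(g_*,k_*)$ in $C^{m'}$.

**Step 4. Smoothness.** Let $w_j$ be the iterates starting from zero, which are smooth. For $|\alpha|=r>s$, the commutator $[\partial^\alpha,\mathcal R]$ maps $X^{r-1}$ to $L^2$. By the Leibniz rule and the Moser estimates,
$$
\|\partial^\alpha w_{j+1}\|_{L^2}\le C\eta''\,\|\partial^\alpha w_j\|_{L^2}+C_r\big(1+\|w_j\|_{H^{r-1}}\big)^2 .
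$$
The constant $C$ does not depend on $r$. It involves only the norm of $\mathcal R:X^0\to L^2$ and the $C^1$ bounds on the coefficients and on $w_j$.

Take $\eta''$ so small that $C\eta''\le1/2$. By induction on $r$, the iterates are bounded in every $H^r$. Their limit is therefore smooth. $\square$

## References

1. L. Andersson and A. D. Rendall, Quiescent cosmological singularities, *Comm. Math. Phys.* 218 (2001).
2. M. F. Atiyah and J. L. Dupont, Vector fields with finite singularities, *Acta Math.* 128 (1972).
3. J. C. Becker and D. H. Gottlieb, Transfer maps for fibrations and duality, *Compositio Math.* 33 (1976).
4. V. A. Belinskii, I. M. Khalatnikov and E. M. Lifshitz, Oscillatory approach to a singular point in the relativistic cosmology, *Adv. Phys.* 19 (1970).
5. F. Beyer and T. A. Oliynyk, Localized big bang stability for the Einstein-scalar field equations, *Arch. Ration. Mech. Anal.* 248 (2024).
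6. F. Beyer, T. A. Oliynyk and W. Zheng, Localized past stability of the subcritical Kasner-scalar field spacetimes, arXiv:2502.09210.
7. Y. Choquet-Bruhat and R. Geroch, Global aspects of the Cauchy problem in general relativity, *Comm. Math. Phys.* 14 (1969).
8. P. T. Chruściel and E. Delay, Existence of non-trivial, vacuum, asymptotically simple spacetimes, *Class. Quantum Grav.* 19 (2002).
9. J. Corvino, Scalar curvature deformation and a gluing construction for the Einstein constraint equations, *Comm. Math. Phys.* 214 (2000).
10. J. Corvino and R. Schoen, On the asymptotics for the vacuum Einstein constraint equations, *J. Differential Geom.* 73 (2006).
11. M. Costabel and A. McIntosh, On Bogovskiĭ and regularized Poincaré integral operators for de Rham complexes on Lipschitz domains, *Math. Z.* 265 (2010).
12. S. Czimek and I. Rodnianski, Obstruction-free gluing for the Einstein equations, arXiv:2210.09663.
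13. T. Damour, M. Henneaux, A. D. Rendall and M. Weaver, Kasner-like behaviour for subcritical Einstein-matter systems, *Ann. Henri Poincaré* 3 (2002).
14. J. Demaret, M. Henneaux and P. Spindel, Non-oscillatory behaviour in vacuum Kaluza–Klein cosmologies, *Phys. Lett. B* 164 (1985).
15. D. Fajman and L. Urban, Cosmic censorship near FLRW spacetimes with negative spatial curvature, *Anal. PDE* 18 (2025).
16. G. Fournodavlos, I. Rodnianski and J. Speck, Stable Big Bang formation for Einstein's equations: the complete sub-critical regime, *J. Amer. Math. Soc.* 36 (2023).
17. A. Franco-Grisales, Localized formation of quiescent big bang singularities, arXiv:2604.02104.
18. A. Franco-Grisales and H. Ringström, Complete asymptotics in the formation of quiescent big bang singularities, arXiv:2602.02373.
19. J. R. Klein and E. B. Williams, Homotopical intersection theory, I, *Geom. Topol.* 11 (2007).
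20. J. Lohkamp, Curvature h-principles, *Ann. of Math.* 142 (1995).
21. Y. Mao, S.-J. Oh and Z. Tao, Initial data gluing in the asymptotically flat regime via solution operators with prescribed support properties, arXiv:2308.13031.
22. J. E. Marsden and F. J. Tipler, Maximal hypersurfaces and foliations of constant mean curvature in general relativity, *Phys. Rep.* 66 (1980).
23. J. Nash, $C^1$ isometric imbeddings, *Ann. of Math.* 60 (1954).
24. H. Oude Groeniger, O. Petersen and H. Ringström, Formation of quiescent big bang singularities, arXiv:2309.11370.
25. H. Ringström, Future stability of the Einstein-non-linear scalar field system, *Invent. Math.* 173 (2008).
26. H. Ringström, *The Cauchy Problem in General Relativity*, European Mathematical Society, 2009.
27. I. Rodnianski and J. Speck, Stable Big Bang formation in near-FLRW solutions to the Einstein-scalar field and Einstein-stiff fluid systems, *Selecta Math.* 24 (2018).
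28. I. Rodnianski and J. Speck, On the nature of Hawking's incompleteness for the Einstein-vacuum equations: the regime of moderately spatially anisotropic initial data, *J. Eur. Math. Soc.* 24 (2022).
29. J. Speck, The maximal development of near-FLRW data for the Einstein-scalar field system with spatial topology $S^3$, *Comm. Math. Phys.* 364 (2018).
30. E. Thomas, Vector fields on manifolds, *Bull. Amer. Math. Soc.* 75 (1969).
31. W. Zheng, Localized Big Bang stability of spacetime dimensions $n\ge4$, arXiv:2601.21677.
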